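# The entropy of an integrable system lives on its flat locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ergodic measure of positive entropy of a $C^\infty$ integrable system is supported on the set where the integrals are dependent to infinite order. Consequently, if the geodesic flow of a $C^\infty$ metric on a closed manifold is integrable by integrals polynomial in the momenta, then its topological entropy is zero. This extends Kolokol'tsov's obstruction from surfaces to all dimensions and answers a question of Bolsinov and Jovanović. We also show that positive entropy excludes real-meromorphic integrability, Hamiltonian or not. The proof extends Zung's conservation property of associated torus actions to typical points of an arbitrary ergodic measure.

## 1. Introduction

Throughout, smooth means $C^\infty$. A tensor field is *flat* at a point if its Taylor series there is zero.

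### Previous results

Kozlov [Koz] and Taimanov [T] found topological obstructions to the real-analytic integrability of geodesic flows. Paternain [P1] conjectured that analytic integrability forces zero topological entropy, and he proved zero entropy for nondegenerate integrals [P2]. Bolsinov and Taimanov [BT1] showed that smooth integrability does not suffice.

The analytic conjecture was recently proved by Chen–Jiang [CJ] and by Liu–Liu–Zhang [LLZ]. The first paper also bounds polynomially the number of geodesics joining almost any two points. The second covers analytic Liouville-integrable Hamiltonians on compact regular energy levels. Both proofs require the system and its integrals to be analytic: [CJ] uses subanalytic finiteness theorems, and [LLZ] uses analytic stratifications.

The most classical integrals of geodesic flows are polynomial in the momenta, that is, Killing tensors. Metrics admitting them need not be analytic; Liouville metrics already depend on arbitrary smooth functions. Kolokol'tsov [Kol] proved in 1982 that no smooth metric on a closed orientable surface of genus greater than one is polynomially integrable. Bolsinov and Jovanović asked [BJ, Question 3.2]:

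> Is there a multidimensional analog of Kolokol'tsov theorem? In other words, are there topological obstructions to polynomial integrability?

They also asked which properties of the integrals guarantee zero entropy [BJ, Question 4.1]. Kruglikov and Matveev [KM] proved zero entropy for the quadratically integrable flows arising from strictly non-proportional geodesically equivalent metrics. They noted that the general polynomial case was open in dimensions above two.

### New results

Let $f$ be a smooth diffeomorphism between open subsets of an $m$-manifold $N$. Let $K$ be a compact subset of its domain with $f(K)=K$. For a flow, take the time-one map. An *invariant tensor* is a smooth tensor field $T$, defined near $K$, with $f^*T=T$ near $K$.

An *integrable structure* is a collection of invariant tensors of one of the following two kinds.

**(H)** A symplectic form $\omega$ and functions $F_1,\dots,F_q$ such that $\omega\wedge\Omega=0$, where
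$$\Omega=dF_1\wedge\dots\wedge dF_q .$$
The equation says that the level sets are isotropic wherever the $F_j$ are independent. It covers Liouville integrability ($q=m/2$) and noncommutative integrability.

**(B)** Vector fields $X_1,\dots,X_p$ and functions $F_1,\dots,F_q$ such that $p+q=m$, $X_iF_j=0$, and $[X_i,X_j]=\sum_k c_{ij}^kX_k$. Here the $c_{ij}^k$ are the structure constants of a nilpotent Lie algebra $\mathfrak n$. Put
$$\Omega=(X_1\wedge\dots\wedge X_p)\otimes(dF_1\wedge\dots\wedge dF_q).$$
Abelian $\mathfrak n$ corresponds to integrability in the sense of Bogoyavlenskij [Bo, Z].

No independence is assumed in either case. The *flat locus* is the compact invariant set
$$\Sigma=\{x\in K:\ \Omega\text{ is flat at }x\}.$$

**Theorem A.** *For any integrable structure, every ergodic invariant probability measure on $K$ with positive entropy is supported on $\Sigma$. Hence $h_{\rm top}(f|_K)=h_{\rm top}(f|_\Sigma)$, and this number is zero if $\Sigma$ is empty.*

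Thus singularities of any finite order are allowed. If $\Omega$ is analytic or quasianalytic, and not identically zero, on a connected neighbourhood of $K$, then $\Sigma=\emptyset$. So Theorem A contains the entropy theorems of [CJ] and [LLZ].

Call a smooth function $F(x,\xi)$ on $T^*M\setminus 0$ *fibrewise analytic* if, in canonical coordinates, $F$ and all its $x$-derivatives are real-analytic in $\xi$ for each fixed $x$. Polynomials in $\xi$ with smooth coefficients are fibrewise analytic.

**Theorem B.** *Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$. Suppose its geodesic flow has $n$ Poisson-commuting integrals that are polynomial in the momenta and independent at one point. Then $h_{\rm top}(g)=0$.*

*More generally, this holds if there are fibrewise analytic integrals $F_1,\dots,F_q$ with $\omega\wedge\Omega=0$ and $\Omega\not\equiv0$.*

**Corollary.** *Under the hypotheses of Theorem B:*

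1. *The group $\pi_1(M)$ has subexponential growth.*
2. *If $\pi_1(M)$ is finite, then $\sum_{i\ge2}\dim(\pi_i(M)\otimes\mathbb Q)<\infty$, and $b_k(M;\mathbb Q)\le\binom nk$ for all $k$.*

Both are known consequences of $h_{\rm top}(g)=0$ for a smooth metric. The first is due to Dinaburg [D]. The second is due to Paternain [P1, Theorem 3.2], with the Betti bound coming from Friedlander–Halperin [FH]; see [BT2, §7].

For $n=2$ the corollary recovers Kolokol'tsov's theorem. In higher dimensions it excludes polynomially integrable smooth metrics on, for example, Sol-manifolds, $T^n\#T^n$ and the K3 surface.

**Theorem C.** *Let $X$ be an analytic vector field on a connected real-analytic $m$-manifold. Suppose there are real-meromorphic vector fields $X_1=X,X_2,\dots,X_p$ and functions $F_1,\dots,F_q$ with*
$$p+q=m,\qquad [X_i,X_j]=0,\qquad X_iF_j=0,\qquad \Omega\not\equiv0,$$
*where $\Omega$ is as in (B). Then the flow of $X$ has zero topological entropy on every compact invariant set.*

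The invariant set may lie entirely inside the poles.

### Method

Zung's principle [Z] is that anything preserved by a dynamical system is also preserved by its associated torus action. He proves it near Liouville tori and at zeros of vector fields [Z, Theorems 2.2 and 6.1]. We construct such an action on the formal neighbourhood of almost every point of an ergodic measure, using the Oseledets splittings of all jet bundles. We then compare the actions attached to two points of one stable manifold and find that they do not commute.

For $y\in K$, let $\mathfrak g_y$ be the Lie algebra of formal vector fields $V$ at $y$ such that $\mathcal L_VT=0$, as a formal series, for every invariant tensor $T$. We do not require $V(y)=0$. The following theorem assumes no integrability.

**Theorem D.** *Let $\mu$ be an ergodic invariant probability measure on $K$ with $h_\mu(f)>0$. Every Borel set of full measure contains a point $y$ for which there are $Z,V\in\mathfrak g_y$ and $c>0$ with*
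$$[Z,V]=cV,\qquad V(y)\neq0 .$$
*In particular, $\mathfrak g_y$ is not nilpotent.*

Theorem A follows because integrability makes $\mathfrak g_y$ nilpotent for $y\notin\Sigma$.

Several ingredients have precedents. Jet cocycles appear in non-stationary normal form theory [GK, Me]. The limit in §3 follows Sternberg's method [St]. That leading terms of invariants have zero Lyapunov weight is used in [LLZ]. The strategy is also akin to Gromov's production of local symmetries from dynamics [Gr] and to the commutativity obstruction of Morales-Ruiz and Ramis [MR]. We use no results from these papers. The ergodic theory we need consists of the theorems of Oseledets and Ledrappier–Young and the variational principle.

## 2. The Lyapunov field and its conservation property

Fix an ergodic invariant probability measure $\mu$ on $K$ and a Riemannian metric on $N$. We use exponential charts of a fixed small radius centred at points of $K$. In these charts, the derivatives of each order of $f^{\pm1}$ and of the transition maps are uniformly bounded.

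For a tensor type $\tau$ and $k\ge0$, let $J^k\tau\to K$ be the vector bundle of $k$-jets of tensor fields of type $\tau$. We norm it by Taylor coefficients in exponential charts. Push-forward $f_*$ is a continuous automorphism of this bundle, so
$$\|f_*^{\pm1}\|\le e^{\Lambda(k,\tau)} \tag{1}$$
for some constant $\Lambda(k,\tau)$.

Apply the two-sided Oseledets theorem [A, Chapters 3–4] to these countably many bundles. It gives an invariant Borel set $R\subset K$ of full measure with the following properties. For $x\in R$ and $E=J^k\tau$, there is a finite equivariant splitting $E_x=\bigoplus_\chi E_x^\chi$, with projections $P_x^\chi$. For each nonzero summand, as $n\to\pm\infty$,
$$|f_*^nv|=e^{\chi n+o(|n|)}|v|\quad\text{uniformly in }v\in E^\chi_x, \tag{2}$$
$$\|P^\chi_{f^nx}\|\le e^{o(|n|)}. \tag{3}$$
Elements of $E_x^\chi$ are said to have *weight* $\chi$. We set $E_x^\chi=0$ if $\chi$ is not an exponent. Error terms may depend on $x$ and on the jet order. No uniformity in the jet order will be needed.

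**Lemma 1.** *Let $x\in R$.*

(a) *A jet $v$ at $x$ has weight $\chi$ if and only if $|f^n_*v|\le e^{\chi n+o(|n|)}$ as $n\to\pm\infty$.*

(b) *Truncation of jets, contraction and the exterior derivative preserve weights. The tensor product and the Lie derivative $(Y,T)\mapsto\mathcal L_YT$ add weights.*

(c) *Every jet of an invariant tensor has weight zero.*

*Proof.* Suppose $v$ satisfies the bound in (a) and $P_x^{\chi'}v\ne0$. By (2) and (3),
$$e^{\chi'n+o(|n|)}=|P^{\chi'}_{f^nx}f_*^nv|\le e^{\chi n+o(|n|)} .$$
Using both signs of $n$ gives $\chi'=\chi$. The converse is (2).

The operations in (b) are linear or bilinear maps between jet bundles, where a derivative lowers the jet order by one. They commute with $f_*$ and are uniformly bounded over $K$. So (b) follows from (a).

If $T$ is invariant, then $f_*^n(j^k_xT)=j^k_{f^nx}T$ is bounded in $n$. So (c) also follows from (a). ∎

Write $T_x^\chi$ for the weight spaces of $T_xN$. Let $A_x$ be the endomorphism of $T_xN$ that multiplies $T_x^\chi$ by $\chi$.

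**Proposition 2.** *For $x\in R$ there is a formal vector field $Z_x$, vanishing at $x$, such that $\mathcal L_{Z_x}$ multiplies every jet of weight $\chi$ by $-\chi$. Moreover:*

(i) *$f_*Z_x=Z_{fx}$;*

(ii) *the linear part of $Z_x$ is $A_x$;*

(iii) *$|j^kZ_{f^nx}|\le e^{o(|n|)}$ for each $k$;*

(iv) *(conservation property) $Z_x\in\mathfrak g_x$.*

*Proof.* On each jet space put $D=-\sum_\chi\chi P_x^\chi$. By Lemma 1(b), these operators commute with truncation, so they define an operator on formal tensors. By the same lemma, $D$ is a derivation of the tensor algebra, and it commutes with contractions and with $d$.

Let $u_1,\dots,u_m$ be exponential coordinates at $x$, and let $\mathfrak m$ be the maximal ideal of $\mathbb R[[u]]$. Since $D$ commutes with truncation, it preserves every power of $\mathfrak m$. On functions it therefore coincides with
$$Z_x=\sum_i(Du_i)\,\partial_{u_i},$$
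and this field vanishes at $x$. The derivation $D-\mathcal L_{Z_x}$ kills all functions. Hence it kills each $du_i$ and, by contraction, each $\partial_{u_i}$. Thus $D=\mathcal L_{Z_x}$ on all formal tensors.

Equivariance of the splittings gives (i). On $0$-jets of vector fields, $\mathcal L_{Z_x}$ is minus the linear part of $Z_x$, which gives (ii). Each jet bundle has finitely many weights, so (3) and the formula for $Z_x$ give (iii). Lemma 1(c) gives (iv). ∎

We call $Z_x$ the *Lyapunov field*. The weights lie in the group $\Gamma\subset\mathbb R$ generated by the Lyapunov exponents of $\mu$. The grading is therefore an action of the torus $\operatorname{Hom}(\Gamma,S^1)$ on the complexified formal neighbourhood of $x$. At a zero of a vector field with real eigenvalues, this is Zung's associated torus action, and $Z_x$ is the semisimple part of the field.

## 3. Transport along an asymptotic pair

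**Proposition 3.** *Let $x\in R$ and $y\in K$ be distinct. Suppose that $\operatorname{dist}(f^nx,f^ny)\le Ce^{-\lambda n}$ for all $n\ge0$, where $\lambda>0$. Then there is $W\in\mathfrak g_y$ with*
$$W(y)\ne0,\qquad |Df^n\,W(y)|\le e^{-\lambda n+o(n)}\quad(n\to+\infty).$$

*Proof.* Put $x_n=f^nx$, $y_n=f^ny$ and $r_n=\operatorname{dist}(x_n,y_n)$. Since $f_*\mathfrak g_y=\mathfrak g_{fy}$, we may replace the pair by a forward iterate. So we assume that every $y_n$ lies well inside the chart at $x_n$. Let $\delta_n\in T_{x_n}N$ be its coordinate vector, so that $|\delta_n|=r_n$. Because $f^{-1}$ is Lipschitz on $K$, there is $\kappa>0$ with
$$r_n\ge r_0e^{-\kappa n}. \tag{4}$$

**Step 1: construction of $W$.** Let $Z_n^\ell$ be the Taylor polynomial of degree $\ell$ of $Z_{x_n}$, regarded as a smooth vector field in the chart at $x_n$. For fixed $\ell'>\ell\geq 1$ and a fixed invariant tensor $T$, consider
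$$\Delta_n^\ell=f^*Z_{n+1}^\ell-Z_n^\ell,\qquad Z_n^{\ell'}-Z_n^\ell,\qquad \mathcal L_{Z_n^\ell}T. \tag{5}$$
By Proposition 2(i) and (iv), each of these fields has zero $(\ell-1)$-jet at $x_n$. By Proposition 2(iii), its derivatives of any fixed order are at most $e^{o(n)}$ on a ball about $x_n$ whose radius does not depend on $n$. If $S_n$ denotes any one of the fields in (5), Taylor's formula gives, for $k<\ell$,
$$|j^k_{y_n}S_n|\le e^{o(n)}r_n^{\ell-k}\le e^{-(\ell-k)\lambda n+o(n)}. \tag{6}$$
Let $\tau$ be the type of $S_n$. Then (1) gives
$$\big|j^k_y\big((f^n)^*S_n\big)\big|\le e^{(\Lambda(k,\tau)-(\ell-k)\lambda)n+o(n)}. \tag{7}$$
The constant $\Lambda(k,\tau)$ does not depend on $\ell$. So for fixed $k$ and $\tau$, the bound (7) decays exponentially once $\ell$ is large.

Let $W_n^\ell$ be the germ at $y$ of $(f^n)^*Z_n^\ell$. Then
$$W^\ell_{n+1}-W^\ell_n=(f^n)^*\Delta_n^\ell .$$
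By (7) for the first field in (5), $j^k_yW_n^\ell$ converges as $n\to\infty$ whenever $\ell$ is large in terms of $k$. By (7) for the second field, the limit does not depend on such $\ell$. The limits for different $k$ are therefore compatible, and they define a formal vector field $W$ at $y$.

For an invariant tensor $T$ we have
$$\mathcal L_{W_n^\ell}T=(f^n)^*\mathcal L_{Z_n^\ell}T .$$
Fix $k$ and take $\ell$ large. The $k$-jet at $y$ of the right side tends to zero, by (7) for the third field. The $k$-jet of the left side tends to that of $\mathcal L_WT$, because the $(k+1)$-jets of $W_n^\ell$ converge. Hence $W\in\mathfrak g_y$.

**Step 2: the value of $W$.** Put $w_n=Df^n\,W(y)\in T_{y_n}N$. For large $\ell$, telescoping gives
$$w_n=Z_n^\ell(y_n)+\sum_{j\ge n}(D_{y_n}f^{\,j-n})^{-1}\Delta_j^\ell(y_j).$$
By (6), $|\Delta_j^\ell(y_j)|=O(e^{-\ell\lambda j/2})$. Let $\Lambda_0$ be the constant in (1) for the tangent bundle, and fix $\ell$ so large that also $\ell\lambda/2>\max(\Lambda_0,2\kappa)$. The sum is then $O(e^{-\ell\lambda n/2})$, which is $O(r_n^2)$ by (4). Proposition 2(ii) and (iii) now give, in the chart at $x_n$,
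$$|w_n-A_{x_n}\delta_n|\le e^{o(n)}r_n^2. \tag{8}$$
Since $\|A_{x_n}\|\le e^{o(n)}$, we obtain $|w_n|\le e^{-\lambda n+o(n)}$.

**Step 3: $W(y)\ne0$.** Suppose $W(y)=0$, so that all $w_n$ vanish. Applying $P^\chi_{x_n}$ to (8) and using (3) gives
$$|P^\chi_{x_n}\delta_n|\le e^{o(n)}r_n^2\qquad(\chi\ne0).$$
Thus $c_n=P^0_{x_n}\delta_n$ satisfies $|\delta_n-c_n|\le e^{o(n)}r_n^2$. It follows that $|c_n|/r_n\to1$. This is already a contradiction if zero is not a Lyapunov exponent.

In general, Taylor's formula gives $\delta_{n+1}=D_{x_n}f\,\delta_n+O(r_n^2)$. Projecting to $T^0_{x_{n+1}}$, we get
$$|c_{n+1}-D_{x_n}f\,c_n|\le e^{o(n)}r_n^2 .$$
Put $b_n=(D_xf^n)^{-1}c_n\in T_x^0$. By (2) with $\chi=0$, for large $n$,
$$|b_n|=e^{o(n)}r_n,\qquad |b_{n+1}-b_n|\le e^{o(n)}r_n^2\le e^{-\lambda n/2}|b_n| .$$
The first relation shows that $b_n\ne0$ for large $n$ and that $b_n\to0$. The second shows that, for a large $n_0$ and all $n\ge n_0$,
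$$|b_n|\ge|b_{n_0}|\prod_{j\ge n_0}\big(1-e^{-\lambda j/2}\big)>0 .$$
These two conclusions contradict each other. ∎

## 4. Proof of Theorem D

We use the following theorem of Ledrappier and Young [LY, Lemma 3.1.1 and Corollary 5.3], stated here for the inverse map. Let $\Phi$ be a $C^2$ diffeomorphism of a closed manifold, and let $\nu$ be an ergodic measure of positive entropy. Then there is a measurable partition $\eta$ such that
$$h_\nu(\Phi)=H_\nu(\Phi\eta\mid\eta)$$
and, for almost every $z$, the atom $\eta(z)$ is contained in
$$W^s(z)=\Big\{z':\ \limsup_{n\to+\infty}\tfrac1n\log\operatorname{dist}(\Phi^nz,\Phi^nz')<0\Big\}.$$
Zero Lyapunov exponents are allowed.

**Lemma 4.** *If $h_\mu(f)>0$, then every Borel set $B\subset K$ of full measure contains two distinct points whose forward orbits converge to each other exponentially.*

*Proof.* We first extend $f|_K$ to a closed manifold. Choose a smooth embedding $\iota:N\to(0,1)^s\subset\mathbb T^s$. Choose smooth maps $\alpha,\beta:\mathbb T^s\to\mathbb T^s$ with $\alpha\iota=\iota f$ and $\beta\iota=\iota f^{-1}$ on $K$. The map
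$$\Phi(u,v)=\big(v+\alpha(u),\ u-\beta(v+\alpha(u))\big)$$
is a diffeomorphism of $\mathbb T^{2s}$, since it is a composition of two shears and a swap. The bi-Lipschitz embedding $x\mapsto(\iota x,0)$ of $K$ conjugates $f|_K$ to a restriction of $\Phi$. We identify $K$ with its image.

Suppose $B$ meets each $W^s(z)$ in at most one point. Almost every conditional measure of $\mu$ on an atom of $\eta$ is concentrated on $B$, so it is a Dirac mass. Then $H_\mu(\Phi\eta\mid\eta)=0$, contradicting $h_\mu(f)>0$. ∎

Now let $B$ be the set given in Theorem D. Lemma 4 provides an exponentially asymptotic pair $x\ne y$ in $B\cap R$. Let $W\in\mathfrak g_y$ be the field from Proposition 3.

Since $y\in R$, jets at $y$ decompose by weight. Choose $\chi$ with $P_y^\chi W(y)\neq0$. By (2), (3) and Proposition 3,
$$e^{\chi n+o(n)}=|P^\chi_{f^ny}Df^n\,W(y)|\le e^{-\lambda n+o(n)},$$
so $\chi<0$.

By Lemma 1(b), the jets $P_y^\chi(j^kW)$ are compatible under truncation. They define a formal vector field $V$ with $V(y)\ne0$.

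For an invariant tensor $T$, the map $j^{k+1}Y\mapsto j^k(\mathcal L_YT)$ preserves weights, by Lemma 1(b) and (c). It therefore commutes with $P_y^\chi$. So $\mathcal L_WT=0$ implies $\mathcal L_VT=0$, and $V\in\mathfrak g_y$.

Finally, Proposition 2 gives $Z_y\in\mathfrak g_y$ and $[Z_y,V]=-\chi V$. ∎

## 5. Proof of Theorem A

**Lemma 5.** *If $y\in K\setminus\Sigma$, then $\mathfrak g_y$ is nilpotent. In case (H) it is abelian.*

*Proof.* We work with formal series at $y$. The ring $\mathbb R[[u]]$ is an integral domain, and the series of $\Omega$ is nonzero. Let $V,W\in\mathfrak g_y$.

*Case (H).* Both fields kill every $F_j$, so $i_V\Omega=i_W\Omega=0$. Contracting $\omega\wedge\Omega=0$ with $V$ and $W$ gives $\omega(V,W)\,\Omega=0$. Hence $\omega(V,W)=0$. Since $\mathcal L_V\omega=0$ and $d\,i_W\omega=\mathcal L_W\omega=0$,
$$i_{[V,W]}\omega=\mathcal L_V\,i_W\omega=d\,(i_Vi_W\omega)=0 .$$
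As $\omega$ is nondegenerate, $[V,W]=0$.

*Case (B).* Let $\mathbb K$ be the fraction field of $\mathbb R[[u]]$. The $dF_j$ are linearly independent over $\mathbb K$, so their common kernel has dimension $m-q=p$. The $X_i$ are independent and lie in this kernel, so they form a basis of it. Thus
$$V=\sum_ia_iX_i,\qquad W=\sum_jb_jX_j$$
with unique $a_i,b_j\in\mathbb K$. Using first $[V,X_j]=0$ and then $[X_i,W]=0$, we get
$$[V,W]=\sum_{i,j}a_i\,(X_ib_j)\,X_j=-\sum_{i,j}a_ib_j\,[X_i,X_j].$$
Let $e_1,\dots,e_p$ be the basis of $\mathfrak n$ with structure constants $c_{ij}^k$. The last formula says that $V\mapsto-\sum_ia_i\otimes e_i$ is an injective Lie algebra homomorphism from $\mathfrak g_y$ to the nilpotent algebra $\mathbb K\otimes\mathfrak n$. ∎

Let $\mu$ be ergodic with positive entropy. If $\mu(\Sigma)=0$, then Theorem D applied to $K\setminus\Sigma$ contradicts Lemma 5. By ergodicity, $\mu(\Sigma)=1$. The statement about topological entropy follows from the variational principle. ∎

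## 6. Proof of Theorem B

Take $N=T^*M\setminus0$, let $K$ be the unit cosphere bundle, and let $f$ be the time-one map of the geodesic flow. The integrals and the canonical symplectic form give a structure of type (H). Let $\widehat\Sigma\subset N$ be the set of all points where $\Omega$ is flat. By Theorem A, it suffices to show that $\widehat\Sigma$ is empty.

First, $\widehat\Sigma$ is a union of fibres. Let $(x,\xi)\in\widehat\Sigma$, and let $a$ be a component of $\Omega$ in canonical coordinates. It is a polynomial in the first derivatives of the $F_j$, so it is fibrewise analytic. For every multi-index $\gamma$, the analytic function $\partial_x^\gamma a(x,\cdot)$ has zero Taylor series at $\xi$. It therefore vanishes on the connected set $T_x^*M\setminus0$. Hence $\Omega$ is flat at every point of this fibre.

Second, $\widehat\Sigma$ is invariant under the geodesic flow, because $\Omega$ is.

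Any two points of $M$ are joined by a geodesic. So if $\widehat\Sigma$ is nonempty, it meets every fibre and therefore equals $N$. This would give $\Omega\equiv0$, contrary to hypothesis. ∎

**Potentials and magnetic fields.** Let $M$ be connected and let $H=\frac12g^{-1}(\xi,\xi)+U(x)$, where $U$ is smooth and $g$ is a smooth metric of any signature. Allow the symplectic form to be twisted by a closed $2$-form on $M$. If this system has integrals polynomial in the momenta with $\omega\wedge\Omega=0$ and $\Omega\not\equiv0$, then it has zero entropy on every compact invariant set.

Indeed, as above, the set where $\Omega$ is flat is invariant and equals $\pi^{-1}(S)$ for a closed set $S\subset M$, where $\pi:T^*M\to M$ is the projection. Let $x\in S$, and let $\varphi^t$ be the flow. In a chart, the maps
$$\xi\mapsto t^{-1}\big(\pi\varphi^t(x,\xi)-x\big)$$
converge uniformly on a closed ball about $0$, as $t\to0$, to the linear isomorphism $g_x^{-1}$. By a degree argument, their images contain a neighbourhood of $0$ for small $t>0$. Thus $S$ is open. Since $S\ne M$, it is empty, and Theorem A applies.

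## 7. Proof of Theorem C

We remove the poles by adding one dimension. Denote the manifold by $N$.

Let $\mathcal I$ be the sheaf of analytic germs $Q$ such that all $QF_j$ and $QX_i$ are analytic. Locally, write the $F_j$ and the components of the $X_i$ as fractions $P_a/Q_0$. Then $\mathcal I$ is the kernel of the map $Q\mapsto(QP_a\bmod Q_0)_a$, so it is coherent. Its stalks are nonzero principal ideals, because rings of convergent power series are factorial. Hence $N$ is covered by open sets $U_\alpha$ on which $\mathcal I$ has a generator $Q_\alpha$, and the ratios $Q_\alpha/Q_\beta$ are nowhere-zero analytic functions.

Glue the sets $U_\alpha\times\mathbb R$ by $t_\beta=(Q_\alpha/Q_\beta)\,t_\alpha$. This gives an analytic line bundle $L\to N$, and $G=t_\alpha Q_\alpha$ is a globally defined analytic function on $L$. Every meromorphic vector field $Y$ on $N$ has a unique meromorphic lift $\widehat Y$ to $L$ with $\widehat YG=0$. Dropping the index $\alpha$, it is
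$$\widehat Y=Y-\frac{YQ}{Q}\,t\,\partial_t .$$
By uniqueness, lifting preserves brackets.

The identities $X(QF_j)=(XQ)F_j$ and $[X,QX_i]=(XQ)X_i$ show that $XQ\in\mathcal I$. So $\widehat X$ is analytic. It is tangent to the zero section, where it equals $X$.

The $q+1$ functions $G,GF_1,\dots,GF_q$ are analytic on $L$. So are the $p$ vector fields
$$Y_i=G^2\widehat X_i=t^2\big(Q\cdot(QX_i)-(QX_i)(Q)\;t\,\partial_t\big).$$
The $Y_i$ commute with each other and with $\widehat X$. The $Y_i$ and $\widehat X$ kill all $q+1$ functions. Since $p+(q+1)=\dim L$, these objects form a structure of type (B) for the flow of $\widehat X$.

The $Y_i$ are generically independent because the $X_i$ are. Also
$$dG\wedge d(GF_1)\wedge\dots\wedge d(GF_q)=G^q\,dG\wedge dF_1\wedge\dots\wedge dF_q\not\equiv0,$$
because $\partial_tG=Q\not\equiv0$. The tensor $\Omega$ of this structure is therefore analytic and nonzero on the connected manifold $L$, so it is nowhere flat. Theorem A, applied to the copy of the given compact invariant set in the zero section, completes the proof. ∎

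## 8. Sharpness and scope

**The flat locus can carry entropy.** The geodesic flow of [BT1], on a three-dimensional Sol-manifold, has positive entropy and three commuting integrals. Two are analytic, and the third is flat along the set carrying the entropy. So a single flat integral is enough to allow positive entropy.

**Nilpotent cannot be replaced by solvable in (B).** Let $B$ be a hyperbolic automorphism of $\mathbb T^2$. Let $\partial_u,\partial_v$ be constant eigenfields with eigenvalues $\rho>1$ and $\rho^{-1}$. On $\mathbb T^2\times\mathbb R^2$ put
$$f(z,a,b)=(Bz,\ \rho a,\ \rho^{-1}b).$$
This map preserves
$$X_1=a\,\partial_u,\qquad X_2=b\,\partial_v,\qquad X_3=a\,\partial_a-b\,\partial_b,\qquad F=ab .$$
The fields kill $F$, and they span a solvable algebra:
$$[X_1,X_2]=0,\qquad [X_3,X_1]=X_1,\qquad [X_3,X_2]=-X_2 .$$
The tensor $\Omega$ is analytic and nonzero. Nevertheless, $f$ has entropy $\log\rho$ on $\mathbb T^2\times\{0\}$.

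**What is not claimed.** For analytically integrable geodesic flows, $\pi_1(M)$ is virtually abelian [T] and geodesic counts grow polynomially [CJ]. We do not prove these finer statements for smooth polynomially integrable metrics.
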